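\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Propagation around an arbitrary radial point]{Propagation of singularities around an arbitrary radial point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A21, 35S05, 37C50}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hS}{\hat\Sigma}
\newcommand{\KK}{\mathcal K}
\newcommand{\lrangle}[1]{\langle #1\rangle}

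\begin{document}

\begin{abstract}
Let $P$ be a pseudodifferential operator with real homogeneous principal symbol $p$. We determine the possible Sobolev wavefront sets of solutions of $Pu=f$ near a radial point of the Hamilton vector field, assuming only that $dp\neq0$ there. The point may be degenerate and the set of radial points may be arbitrary. We prove that singularities propagate along Hausdorff limits of bicharacteristics: toward lower frequency below a threshold order, and toward higher frequency for solutions known to be more regular than the threshold. Conversely, every closed invariant set obeying this law is the Sobolev wavefront set of a solution. The same results hold around any compact invariant set on which the frequency grows exponentially and the linearized flow has a spectral gap, and an example shows that the gap is needed. The proof combines a shadowing lemma with a commutant which is not homogeneous.
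\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Consider a pseudodifferential operator $P$ whose principal symbol $p$ is real and homogeneous, with $dp\neq0$ on the characteristic set. Where the Hamilton vector field $H_p$ is not radial, the work of Duistermaat and H\"ormander \cite{DH} describes the singularities of solutions completely: they fill out bicharacteristics, and microlocally they obey no other constraint. At a radial point the bicharacteristic is a single ray and this description is empty. The purpose of this paper is to supply the description at every radial point.

Radial points have so far been treated one geometry at a time. Guillemin and Schaeffer \cite{GS} analyzed isolated nonresonant ones by means of a normal form. Hassell, Melrose and Vasy \cite{HMV1,HMV2} treated nondegenerate ones, resonances included; see also \cite{HS,BFRZ}. At the other extreme, Melrose \cite{Me} and Vasy \cite{Va} proved estimates around a Lagrangian source or sink taken as a whole. Haber and Vasy \cite{HV} localized these to one point of a Lagrangian submanifold of radial points, and Haber \cite{Ha} found a normal form there. There are versions for invariant sources, sinks and saddles \cite{DZ,HiV}, for Besov spaces \cite{Wa} and for analytic singularities \cite{GZ}; a recent account of the subject is \cite{HJS}. All of these results prescribe how the flow approaches the radial set. In general nothing of the kind is available: every vector field vanishing at a point of $\RR^{n-1}$ occurs as part of the flow near some radial point (Section~\ref{sect:examples}).

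We show that there is nevertheless one law for all radial points. Singularities propagate along \emph{limit bicharacteristics}, which are Hausdorff limits of bicharacteristic arcs leaving a neighborhood of the point. The direction of propagation depends on whether the Sobolev order is below or above the usual threshold. We then prove that nothing else is true, so that we obtain an exact list of the sets which occur as Sobolev wavefront sets of solutions.

The Sobolev propagation theorem of \cite{HV} is a special case. In other geometries the law has consequences with no counterpart there. Singularities may be forced to travel, in one direction only, along a curve consisting of radial points. They may also remember on which side of a saddle connection they arrived, which no homogeneous commutant can detect. Through the Fourier transform (see \cite[Section 3.1]{HMV2}), the results also apply at the radial points of $\Delta+V-E$ for an arbitrary smooth potential $V$ which is homogeneous of order zero near infinity, if $E$ is not a critical value of $V$ at infinity. The analysis of \cite{HMV2} requires $V$ to be a Morse function at infinity.

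Sections~\ref{sect:setup}--\ref{sect:cosphere} contain notation and definitions. The theorems are stated in Section~\ref{sect:statements} and their proofs are outlined in Section~\ref{sect:sketch}, where the thresholds are also given. Section~\ref{sect:dynamics} contains the dynamical part of the argument. In Section~\ref{sect:commutator} we prove the propagation theorem, granting the existence of certain symbols, and in Section~\ref{sect:construction} we build them. Section~\ref{sect:converse} proves the converse. Section~\ref{sect:examples} recovers the Lagrangian case and gives three examples.

\subsection{Basic Setup}\label{sect:setup}

Let $X$ be a manifold without boundary, of dimension $n\geq2$, equipped with a smooth positive density. Operators are properly supported, and $\Psi^m(X)$ is the class with symbols in $S^m=S^m_{1,0}$. Throughout, $P\in\Psi^m(X)$ has a real principal symbol $p$, homogeneous of degree $m$. Our sign convention is that $i[P,A]$ has principal symbol $H_p\sigma(A)$. We write $\Sigma=p^{-1}(0)\subset T^*X\setminus o$, and $\hS$ for its image in the cosphere bundle $S^*X$.

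Wavefront sets are regarded as subsets of $S^*X$. Thus $x\notin\WF^s(u)$ if $Au\in H^s_{\mathrm{loc}}$ for some $A\in\Psi^0$ elliptic at $x$, and $\WF'(A)$ is the microsupport of $A$. We say that $A$ is the identity near $Z\subset S^*X$ if $\WF'(\Id-A)\cap Z=\emptyset$. The $H^r$ norm is $\|\cdot\|_r$, and $\|\cdot\|=\|\cdot\|_0$. Distances in $S^*X$ refer to a fixed Riemannian metric.

\subsection{Standard Propagation of Singularities}\label{sect:standard}

\begin{thm}[Duistermaat--H\"ormander {\cite[Theorem 6.1.1$'$]{DH}}]\label{thm:DH}
For $u\in\mathcal D'(X)$, the set $\WF^s(u)\setminus\WF^{s-m+1}(Pu)$ is contained in $\hS$ and is invariant under the bicharacteristic flow in $\hS\setminus\WF^{s-m+1}(Pu)$.
\end{thm}

By a \emph{radial point} we mean a point $q\in\hS$ over which $H_p$ is a nonzero multiple of $\xi\cdot\partial_\xi$. The word ``nonzero'' is the condition $dp\neq0$. Every point of $\hS$ at which $dp\neq0$ is thus either a radial point or a point of real principal type.

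\subsection{The cosphere bundle picture}\label{sect:cosphere}

Fix a positive function $\zeta$ on $T^*X\setminus o$, homogeneous of degree $1$, and put $\ell=\log\zeta$. This identifies $T^*X\setminus o$ with $\RR_\ell\times S^*X$. Where $H_p\zeta\neq0$, for instance near a radial point, $\hS$ is a smooth hypersurface and
\begin{equation}\label{eq:W}
\frac{\zeta}{H_p\zeta}\,H_p=\partial_\ell+W
\end{equation}
for a vector field $W$ on $S^*X$ tangent to $\hS$. Let $\varphi_t$ be the flow of $W$. The radial points are the zeros of $W$ in $\hS$. The orientation is chosen so that the frequency $\zeta$ is multiplied by $e^t$ in time $t$.

Let $U\subset S^*X$ be open, with compact closure in the region where $W$ is defined. An \emph{ascending arc} in $U$ is a curve $\varphi_t(y)$, $0\le t\le T$, contained in $U\cap\hS$. A \emph{descending arc} is defined in the same way with $\varphi_{-t}(y)$. In both cases $y$ is the initial point.

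\begin{define}\label{def:limit}
An \emph{ascending limit bicharacteristic from $x\in U$} is a compact set $\Gamma\subset\overline U$ which meets $\partial U$ and is the Hausdorff limit of ascending arcs in $U$ whose initial points tend to $x$. It \emph{lies in} $K\subset U$ if $\Gamma\cap U\subset K$.

We denote by $\KK_+(U)$ the family of relatively closed sets $K\subset U\cap\hS$ such that
\begin{enumerate}
\item[(a)] every arc in $U$ which meets $K$ is contained in $K$, and
\item[(b)] from every $x\in K$ there is an ascending limit bicharacteristic lying in $K$.
\end{enumerate}
Descending limit bicharacteristics and the family $\KK_-(U)$ are defined likewise, with descending arcs.
\end{define}

No bound is imposed on the duration of the approximating arcs. A point may have many limit bicharacteristics, or none, in which case it belongs to no $K$ in the family. (Dencker \cite{De} uses the same term for limits of bicharacteristics at double characteristics.)

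Our arguments apply to sets larger than a point.

\begin{define}\label{def:gap}
A compact set $R\subset\hS$ is \emph{dilating} if $H_p\zeta\neq0$ on $R$ and $R$ is invariant under $\varphi_t$. It \emph{has a gap} if, for some $\gamma\in(0,\frac14)$, the cocycle $M_t=e^{\gamma t}d\varphi_t$ is hyperbolic. This means that there are an invariant splitting $T\hS|_R=E^+\oplus E^-$ and constants $C,c>0$ with
\[
|M_{\mp t}v|\le Ce^{-ct}|v|\qquad(v\in E^\pm,\ t\geq0).
\]
\end{define}

A radial point is a dilating set, and \emph{it always has a gap}: choose $\gamma$ so that no eigenvalue of the linearization of $W|_{\hS}$ has real part $-\gamma$. By Floquet theory the same is true of any dilating closed orbit. A dilating hyperbolic set has a gap for all small $\gamma$.

\subsection{Statement of Theorems}\label{sect:statements}

We begin with the case of one point and of an operator which is, for instance, classical.

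\begin{thm}\label{thm:point}
Let $q$ be any radial point of $P$, and suppose that $\sigma_{m-1}(\frac{P-P^*}{2i})$ has a homogeneous representative. There is $s_0\in\RR$ with the following properties.
\begin{itemize}
\item Given $s<s_0$, there is a neighborhood $U_0$ of $q$ such that, for all open $U\subset U_0$,
\[
\bigl\{\WF^s(u)\cap U:\ \WF^{s-m+1}(Pu)\cap U=\emptyset\bigr\}=\KK_-(U).
\]
\item Given $s_1>s_0$, there is a neighborhood $U_0$ of $q$ such that, for all $s>s_1$ and all open $U\subset U_0$,
\[
\bigl\{\WF^s(u)\cap U:\ \bigl(\WF^{s-m+1}(Pu)\cup\WF^{s_1}(u)\bigr)\cap U=\emptyset\bigr\}=\KK_+(U).
\]
\end{itemize}
\end{thm}

This is contained in the next two theorems, in which the lower order terms are arbitrary. The thresholds $s_-\le s_+$ of a dilating set are defined in Section~\ref{sect:thresholds}. In the situation of Theorem~\ref{thm:point} they coincide.

\begin{thm}\label{thm:general}
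Let $R$ be a dilating set with a gap, and let $u\in\mathcal D'(X)$.
\begin{itemize}
\item[$(-)$] Given $s<s_-$, there is a neighborhood $U_0$ of $R$, independent of $u$, such that if $U\subset U_0$ is open and disjoint from $\WF^{s-m+1}(Pu)$, then $\WF^s(u)\cap U\in\KK_-(U)$.
\item[$(+)$] Given $s_1>s_+$, there is a neighborhood $U_0$ of $R$, independent of $u$, such that if $s>s_1$ and $U\subset U_0$ is open and disjoint from $\WF^{s-m+1}(Pu)$ and $\WF^{s_1}(u)$, then $\WF^s(u)\cap U\in\KK_+(U)$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:converse}
Let $s$ and $U$ be as in case $(\pm)$ of Theorem~\ref{thm:general}, and let $K\in\KK_\pm(U)$. Then there is $u\in\bigcap_{r<s}H^r_{\mathrm{loc}}(X)$ with
\[
\WF(Pu)\cap U=\emptyset,\qquad \WF^s(u)\cap U=K.
\]
\end{thm}

One can use Theorem~\ref{thm:general} without computing any limits. It suffices to control the actual bicharacteristics which leave $U$, however long they take to do so.

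\begin{cor}\label{cor:control}
In case $(\pm)$ of Theorem~\ref{thm:general}, suppose that $\overline U$ lies in the interior of $U_0$ and that the hypotheses on $u$ hold on $\overline U$. Let $V\subset U$ be open and let $Z\subset\overline U$ be compact. Suppose that for each $y\in V\cap\hS$ the curve $\varphi_{\pm t}(y)$, $t\geq0$, either remains in $U$ forever, or meets $Z$ no later than it first meets $\partial U$. If $\WF^s(u)\cap Z=\emptyset$, then $\WF^s(u)\cap V=\emptyset$.
\end{cor}

Indeed, the theorem applies in an open set slightly larger than $\overline U$, and there every limit bicharacteristic from a point of $V$ meets $Z$.

\begin{rmk}
In case $(+)$, if $\WF(Pu)\cap U=\emptyset$, then also $\WF(u)\cap U\in\KK_+(U)$. This is because $\WF(u)$ is the closure of $\bigcup_s\WF^s(u)$, and a Hausdorff limit of limit bicharacteristics is again one. We claim the converse only for finite $s$. We make no statement for $s\in[s_-,s_+]$. The a priori regularity in case $(+)$ cannot be omitted (consider $zD_z$ and the Heaviside function), but we do not determine how far it can be weakened at a particular radial point.
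\end{rmk}

\subsection{Sketch of Proofs}\label{sect:sketch}

Take $m=1$ and $H_p=\partial_\ell+W$, and let $\beta=\sigma_0(\frac{P-P^*}{2i})$. If $A$ has symbol $\zeta^s\chi$, then $i(P^*A^*A-A^*AP)$ has symbol
\[
\zeta^{2s}\bigl(2(s+\beta)\chi^2+H_p(\chi^2)\bigr).
\]
The sign of $s+\beta$ is determined by the side of the threshold on which $s$ lies. We need a cutoff $\chi$ for which $H_p(\chi^2)$ has the same sign, except where $u$ is already known to be regular. The usual choice is a smooth function on $S^*X$. The hypotheses above do not provide one, as Section~\ref{sect:memory} shows.

We instead let $\chi$ vary on the scale $\zeta^{-1/4}$. Roughly, $\chi$ is the indicator function of the set which can be reached from the point $x$ by following the flow with errors of size $\zeta^{-\gamma}$. Since $\zeta$ changes exponentially along the flow, these errors are exponentially small in time. Such approximate arcs are shadowed by true arcs as soon as $M_t$ is hyperbolic, and at a fixed point this costs no assumption. Hence, if no limit bicharacteristic from $x$ lies in $\WF^s(u)$, then $\chi$ can be cut off in the region where $u$ is regular. For the converse, a Baire category argument reduces the problem to disproving one estimate. We do that with quasimodes on the arcs approximating a limit bicharacteristic.

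Several ingredients have antecedents. Shadowing with exponential weights is a known idea in dynamics \cite{Hi,Pi}, and the use of quadratic forms goes back to Lewowicz \cite{Le}; we prove the version that we need. Our weight is a variant of the Ma\~n\'e potential, which Fathi and Pageault \cite{FP} use to construct Lipschitz Lyapunov functions. The regularization follows \cite{Va,HV}, and the category argument is modeled on \cite[Section 26.1]{H4}.

\subsubsection{Explicit formulas for the thresholds}\label{sect:thresholds}

Over a neighborhood of $R$, define symbols of order $0$ by
\[
f=\frac{m-1}2-\frac{\zeta}{H_p\zeta}\,\sigma_{m-1}\Bigl(\frac{P-P^*}{2i}\Bigr),\qquad
f_T(\ell,y)=\frac1T\int_0^Tf(\ell+t,\varphi_t(y))\,dt .
\]
Then
\[
s_-=\liminf_{T\to\infty}\ \liminf_{y\to R,\ \ell\to\infty}f_T,\qquad
s_+=\limsup_{T\to\infty}\ \limsup_{y\to R,\ \ell\to\infty}f_T .
\]
If $R=\{q\}$, both numbers lie between the lower and upper limits of $f$ as $y\to q$ and $\ell\to\infty$. Those limits are the thresholds of \cite{HV}. If moreover $f$ is homogeneous, then $s_-=s_+=f(q)$, and this is the number $s_0$ in Theorem~\ref{thm:point}.

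\section{Classical Dynamics}\label{sect:dynamics}

In this section $R$ is a dilating set with a gap, and we work on the manifold $\hS$ near $R$.

\subsection{Shadowing}

\begin{lem}\label{lem:form}
On a neighborhood of $R$ in $\hS$ there is a smooth nondegenerate quadratic form $Q$ on $T\hS$ such that $\mathrm{Lie}_WQ+2\gamma Q$ is positive definite.
\end{lem}

\begin{proof}
Let $Q(v)=\int_0^T(|M_tv|^2-|M_{-t}v|^2)\,dt$. Then
\[
(\mathrm{Lie}_WQ+2\gamma Q)(v)=\frac d{dt}\Big|_{t=0}Q(M_tv)=|M_Tv|^2+|M_{-T}v|^2-2|v|^2 .
\]
By hyperbolicity this is at least $|v|^2$ over $R$ if $T$ is large. For $0\neq v\in E^-$, the function $Q(M_tv)$ then increases strictly to $0$ as $t\to\infty$, so $Q(v)<0$. Similarly $Q$ is positive definite on $E^+$. Thus $Q$ is nondegenerate over $R$. Both conclusions persist near $R$.
\end{proof}

Fix a compact neighborhood $N$ of $R$ in $\hS$, inside the open set where Lemma~\ref{lem:form} holds. We shall always take $U_0$ so small that $\overline{U_0}\cap\hS\subset N$.

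\begin{lem}\label{lem:shadow}
There are $C,\epsilon_0>0$, independent of $T$, with the following property. If $y:[0,T]\to N$ is piecewise smooth and
\[
\epsilon:=\int_0^Te^{\gamma t}\,|\dot y-W(y)|\,dt\le\epsilon_0,
\]
then there is an integral curve $\tilde y$ of $W$ in $\hS$ with $\dist(y(t),\tilde y(t))\le C\epsilon$ for $0\le t\le T$.
\end{lem}

\begin{proof}
For $T\le1$ this follows from Gronwall's inequality, so let $T\geq1$. We look for $\tilde y=\exp_yv$, using the exponential map and the Levi-Civita connection of $\hS$. For small $v$, the equation $\dot{\tilde y}=W(\tilde y)$ takes the form
\[
\nabla_tv=\nabla_vW+N_1(y,v)+N_2(y,v)(\dot y-W(y)),
\]
where $N_1,N_2$ are smooth and $N_1$ vanishes to second order at $v=0$. With $w=e^{\gamma t}v$, this reads $\mathcal Lw=\mathcal N(w)$, where
\[
\mathcal Lw=\nabla_tw-\nabla_wW-\gamma w,\qquad
\mathcal N(w)=e^{\gamma t}\bigl(N_1(y,v)+N_2(y,v)(\dot y-W(y))\bigr).
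\]
Put $[w]=\|w\|_{L^2(0,T)}+\|w\|_{L^\infty(0,T)}$. Since $\gamma>0$, for small $[w],[w']$ we have
\begin{equation}\label{eq:nonlinear}
\begin{aligned}
\|\mathcal N(w)\|_{L^1}&\le C([w]^2+\epsilon),\\
\|\mathcal N(w)-\mathcal N(w')\|_{L^1}&\le C([w]+[w']+\epsilon)\,[w-w'].
\end{aligned}
\end{equation}

Let $E_0$ be a maximal subspace at $y(0)$ on which $Q$ is positive definite, and let $E_T$ be a maximal subspace at $y(T)$ on which it is negative definite. The signature of $Q$ is constant along $y$, so $\dim E_0+\dim E_T=\dim\hS$. We impose the boundary conditions $w(0)\in E_0$ and $w(T)\in E_T$. Now
\[
\frac d{dt}Q(w)=(\mathrm{Lie}_WQ+2\gamma Q)(w)+2Q(w,\mathcal Lw)+(\nabla_{\dot y-W}Q)(w),
\]
and $Q(w(T))-Q(w(0))\le0$. Integration gives
\[
\|w\|_{L^2}^2\le C\|\mathcal Lw\|_{L^1}\|w\|_{L^\infty}+C\epsilon\|w\|_{L^\infty}^2 .
\]
The inequality $|\nabla_tw|\le C|w|+|\mathcal Lw|$, used on intervals of length one, gives $\|w\|_{L^\infty}\le C(\|w\|_{L^2}+\|\mathcal Lw\|_{L^1})$. For small $\epsilon$ we conclude that
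\[
[w]\le C\|\mathcal Lw\|_{L^1},
\]
with $C$ independent of $T$ and $y$. In particular, solutions of the linear boundary problem are unique. By the count of dimensions they exist for every right side in $L^1$. By \eqref{eq:nonlinear}, $\mathcal L^{-1}\mathcal N$ is a contraction of a ball $[w]\le C'\epsilon$ if $\epsilon_0$ is small. Its fixed point gives $\tilde y$, and $|v|\le|w|\le C'\epsilon$.
\end{proof}

\subsection{Geometric Lemma}\label{sect:geometric}

Fix a sign $\pm$. Arcs and limit bicharacteristics are now ascending for $+$ and descending for $-$, and we set
\[
Y=\pm(\partial_\ell+W)\quad\text{on }\RR\times\hS .
\]
Let $U\subset U_0$ be open, let $K\subset U\cap\hS$ be relatively closed, and let $x\in K$. Assume that
\begin{equation}\label{eq:nolimit}
\text{no limit bicharacteristic from $x$ lies in $K$.}
\end{equation}
Write $\rho(y)=\dist(y,\partial U)$. There is then $\delta>0$ with $\rho(x)>10\delta$ such that
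\begin{equation}\label{eq:noarc}
\begin{gathered}
\text{no arc in $U$ starts in $B(x,5\delta)$, ends in $\{\rho\le5\delta\}$,}\\
\text{and stays within distance $5\delta$ of $K$.}
\end{gathered}
\end{equation}
Otherwise there would be such arcs for a sequence $\delta\to0$. A subsequence would converge in the Hausdorff metric, contradicting \eqref{eq:nolimit}. Put
\[
\Omega=\{y\in U\cap\hS:\ \dist(y,K)<3\delta,\ \rho(y)>2\delta\}.
\]

\begin{lem}\label{lem:geometric}
For large $\ell_0$ there is a locally Lipschitz function $F_0:(\ell_0,\infty)\times\Omega\to[0,1]$ such that
\begin{enumerate}
\item $F_0(\ell,y)=0$ if $y\in B(x,\delta)$, and $F_0(\ell,y)=1$ if $\rho(y)\le4\delta$;
\item $|dF_0|\le e^{\gamma\ell}$ and $YF_0\le0$ almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
For a piecewise smooth path $z(t)=(\ell(t),y(t))$, $0\le t\le T$, in $(\ell_0,\infty)\times\Omega$, define its cost to be
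\[
\int_0^Te^{\gamma\ell(t)}\,|\dot z-Y(z)|\,dt .
\]
Let $F_0(z)$ be the smaller of $1$ and the infimum of the costs of paths which end at $z$ and have $y(0)\in B(x,\delta)$. Clearly $F_0=0$ over $B(x,\delta)$. A path can be prolonged along $Y$ at no cost, so $F_0$ is nonincreasing along $Y$. It can also be prolonged by a short geodesic segment, run through in arbitrarily short time, at a cost arbitrarily close to the integral of $e^{\gamma\ell}$ over the segment. This proves (2).

Suppose that a path of cost less than $1$ starts over $B(x,\delta)$ and ends over $\{\rho\le4\delta\}$. For $\ell_0\geq0$ we have $\int_0^T|\dot\ell\mp1|\,dt\le1$. Hence
\[
\ell(t)\geq\ell_0-1+t\ \ \text{in case $+$},\qquad
\ell(t)\geq\ell_0-1+(T-t)\ \ \text{in case $-$}.
\]
Thus $y(t)$ in the first case, and $y(T-t)$ in the second, satisfies the hypothesis of Lemma~\ref{lem:shadow} with $\epsilon\le e^{\gamma(1-\ell_0)}$. If $\ell_0$ is large, we obtain an integral curve of $\pm W$ which remains at distance less than $\delta$ from $y(t)$. It is an arc in $U$ of the kind excluded by \eqref{eq:noarc}. This proves (1).
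\end{proof}

\section{Commutator Argument}\label{sect:commutator}

\subsection{Normalization}\label{sect:normalization}

Theorems~\ref{thm:general} and \ref{thm:converse} involve $P$ only near $R$. After cutting off, we may therefore assume that $X$ is compact.

Let $a=\zeta/H_p\zeta$ near $R$, and write $|a|=\zeta^{1-m}e^{2g_0}$. Let $E\in\Psi^{1-m}$ be symmetric, with a real homogeneous principal symbol equal to $a$ near $R$. The Hamilton vector field of the symbol of $EP$ equals $\partial_\ell+W$ on $\Sigma$ near $R$. Moreover
\[
\sigma_0\Bigl(\frac{EP-P^*E}{2i}\Bigr)=a\,\sigma_{m-1}\Bigl(\frac{P-P^*}{2i}\Bigr)+\frac12H_pa=-f+(\partial_\ell+W)g_0 .
\]
The symbol $g_1=T^{-1}\int_0^T(T-t)f(\ell+t,\varphi_t(y))\,dt$ satisfies $(\partial_\ell+W)g_1=f_T-f$. Conjugating $EP$ by an elliptic operator of order $0$ with symbol $e^g$ adds $(\partial_\ell+W)g$ to the displayed symbol on $\Sigma$. For $g=-g_0-g_1$ the result is $-f_T$. Choose $T$ so that the upper limit of $f_T$ at $R$ is less than $s_1$ in case $(+)$, or so that its lower limit is greater than $s$ in case $(-)$.

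These operations affect neither the flow on $\hS$ nor the assertions to be proved. We may thus assume the following over a neighborhood of $\overline{U_0}$, once $U_0$ is small. The order is $m=1$, we have $H_p=\partial_\ell+W$ on $\Sigma$, the function $H_p\ell$ is positive, and $\beta=\sigma_0(\frac{P-P^*}{2i})$ satisfies, for some $c>0$ and all large $\zeta$,
\begin{equation}\label{eq:sign}
\pm(\beta+\mu H_p\ell)\geq c\qquad
\begin{cases}\text{for all }\mu\geq s_1&\text{in case }(+),\\ \text{for all }\mu\le s&\text{in case }(-).\end{cases}
\end{equation}
This fixes $U_0$.

\subsection{The symbols}

We use the classes $S^r_*=S^r_{3/4,1/4}$ and the corresponding operators $\Psi_*^r$. Let $\Op$ be obtained by patching left quantizations, with $\Op(1)=\Id$. We recall the following standard facts \cite[Chapter XVIII]{H3}, all of which hold uniformly for bounded families.
\begin{itemize}
\item Principal symbols of operators in $\Psi^r_*$ are defined modulo $S_*^{r-1/2}$, and obey the usual rules for products and adjoints. Operators in $\Psi_*^0$ are bounded on Sobolev spaces.
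\item If $A\in\Psi_*^0$ has principal symbol $a$, then $i[P,A]-\Op(H_pa)\in\Psi_*^{-1/4}$.
\item (Sharp G\r{a}rding inequality.) If $0\le b\in S_*^{1/4}$, then $\re\lrangle{\Op(b)v,v}\geq-C\|v\|^2_{-1/8}$.
\item Say that $D$ is \emph{carried by} a closed set if, in each chart, its full symbol is an asymptotic sum of symbols supported in that set. This property is preserved by adjoints and by composition with pseudodifferential operators. If $\chi\in S^0_*$ equals $1$ near the set for large $\zeta$, then $D$ agrees with $D\Op(\chi)$ and with $\Op(\chi)^*D$ modulo $\Psi^{-\infty}$.
\end{itemize}
Let $\nu=\frac12(\frac14-\gamma)$, so that $0<\nu<\frac18$.

\begin{lem}\label{lem:symbols}
Let $U$, $K$, $x$ be as in Section~\ref{sect:geometric}, with \eqref{eq:nolimit} in force. There are an open set $O\Subset U$ and real symbols $\chi_0,\chi_1,\ldots\in S^0_*$, supported over $O$, such that
\[
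\pm H_p(\chi_k^2)=b_k+e_k+p\,h_k+j_k
\]
and
\begin{enumerate}
\item for large $\zeta$, $\chi_0=1$ over a neighborhood of $x$, and $\chi_{k+1}=1$ near $\supp\chi_k$;
\item $b_k\in S_*^{1/4}$, $e_k\in S_*^0$, $h_k\in S_*^{-3/4}$ and $j_k\in S_*^{-2\nu}$ are supported in $\supp\chi_k$;
\item $b_k\geq0$;
\item $e_k$ is supported over a compact set $Z_k\subset O\setminus K$.
\end{enumerate}
\end{lem}

The proof is in Section~\ref{sect:construction}. Put $A_k=\Op(\chi_k)$. Choose $B_k,G\in\Psi^0$ such that $B_k$ is the identity near $Z_k$ with $\WF'(B_k)\subset O\setminus K$, and $G$ is the identity near $\overline O$ with $\WF'(G)\subset U$.

\begin{lem}\label{lem:estimate}
Let $P'-P$ range over a bounded subset of $\Psi^0$. Suppose that $\beta'=\sigma_0(\frac{P'-P'^*}{2i})$ satisfies $\pm\beta'\geq c$ over $O$ for $\zeta$ larger than a fixed constant. Then for all $k$ and $M$ there is $C$, independent of $P'$, such that
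\begin{equation}\label{eq:estimate}
\|A_kv\|\le C\bigl(\|GP'v\|+\|B_kv\|+\|A_{k+1}v\|_{-\nu}+\|v\|_{-M}\bigr)
\end{equation}
whenever $v\in L^2$ and $P'v\in L^2$.
\end{lem}

\begin{proof}
Since $P'$ has order one, Friedrichs' lemma shows that $v$ is a limit of smooth functions in the norm $\|v\|+\|P'v\|$. So we may take $v$ smooth. The operator
\[
D=i(P'^*A_k^*A_k-A_k^*A_kP')
\]
satisfies $\lrangle{Dv,v}=2\im\lrangle{A_kP'v,A_kv}$. It equals $\Op(H_p(\chi_k^2)+2\beta'\chi_k^2)$ modulo $\Psi_*^{-1/4}$. By Lemma~\ref{lem:symbols},
\[
\pm D=2cA_k^*A_k+\Op(b)+\Op(e_k)+\Op(h_k)P'+D',\qquad D'\in\Psi_*^{-2\nu}.
\]
Here $b\geq0$ is $b_k+2(\pm\beta'-c)\chi_k^2$, cut off to large $\zeta$.

All of these operators are carried by $\supp\chi_k$. In the quadratic forms of $\Op(b)$ and $D'$ we may therefore replace $v$ by $A_{k+1}v$, with an error $O(\|v\|_{-M}^2)$. Since $\nu<\frac18$, the sharp G\r{a}rding inequality gives
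\[
\re\lrangle{(\Op(b)+D')v,v}\geq-C\bigl(\|A_{k+1}v\|_{-\nu}^2+\|v\|_{-M}^2\bigr).
\]
Inserting $B_k$, $G$ and $A_{k+1}$ in the remaining terms, we get
\begin{align*}
|\lrangle{\Op(e_k)v,v}|&\le C\bigl(\|B_kv\|^2+\|v\|_{-M}^2\bigr),\\
|\lrangle{\Op(h_k)P'v,v}|&\le C\bigl(\|GP'v\|^2+\|A_{k+1}v\|_{-3/4}^2+\|v\|_{-M}^2\bigr),\\
|\lrangle{Dv,v}|&\le c\|A_kv\|^2+C\bigl(\|GP'v\|^2+\|v\|_{-M}^2\bigr).
\end{align*}
These four inequalities imply \eqref{eq:estimate}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Let $K=\WF^s(u)\cap U$. By Theorem~\ref{thm:DH}, $K$ is contained in $\hS$ and has property (a) of Definition~\ref{def:limit}. Suppose that (b) fails at $x\in K$, and take the operators constructed above. We shall show that $x\notin\WF^s(u)$, which is a contradiction.

In case $(-)$, choose any $s_1<s$ with $u\in H^{s_1}(X)$. In both cases, replace $u$ by $G'u$, where $G'\in\Psi^0$ is the identity near $\WF'(G)$ and $\WF'(G')\subset U$. Then
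\begin{equation}\label{eq:localized}
\begin{gathered}
u\in H^{s_1}(X),\qquad Pu\in H^{s_1}(X),\\
\WF^s(Pu)\cap\WF'(G)=\emptyset,\qquad \WF^s(u)\cap O=K\cap O.
\end{gathered}
\end{equation}

We claim that $A_ku\in H^r$ for all $k$ and all $r\le s$. This holds for $r\le s_1$. Let $s_1<r\le s$, and assume the claim for $r-\nu$. For $0\le\epsilon\le1$, let $\Lambda_\epsilon$ quantize a positive symbol equal to
\[
w_\epsilon=\zeta^r(1+\epsilon\zeta)^{s_1-r}\qquad\text{for }\zeta\geq1 .
\]
The functions $w_\epsilon^{\pm1}$ satisfy symbol estimates relative to their own size, uniformly in $\epsilon$. Hence $\Lambda_\epsilon$ has a parametrix $\Lambda_\epsilon^-$ with errors bounded in $\Psi^{-\infty}$. Put $P_\epsilon=\Lambda_\epsilon P\Lambda_\epsilon^-$. Then $P_\epsilon-P$ is bounded in $\Psi^0$, and
\[
\sigma_0\Bigl(\frac{P_\epsilon-P_\epsilon^*}{2i}\Bigr)=\beta+H_p\log w_\epsilon=\beta+\mu H_p\ell,\qquad
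\mu=r-(r-s_1)\frac{\epsilon\zeta}{1+\epsilon\zeta}\in[s_1,s].
\]
By \eqref{eq:sign}, Lemma~\ref{lem:estimate} applies to the family $P_\epsilon$.

For $\epsilon>0$ we have $\Lambda_\epsilon\in\Psi^{s_1}$, so $v=\Lambda_\epsilon u$ and $P_\epsilon v$ belong to $L^2$. Consider the right side of \eqref{eq:estimate} as $\epsilon\to0$. The terms $\|GP_\epsilon v\|$ and $\|B_kv\|$ are bounded by \eqref{eq:localized}, and so is $\|v\|_{-M}$ if $M\geq s-s_1$. The operator $A_{k+1}\Lambda_\epsilon$ agrees with $A_{k+1}\Lambda_\epsilon A_{k+2}$ up to a bounded family of smoothing operators. Thus $\|A_{k+1}v\|_{-\nu}$ is bounded by the inductive hypothesis.

It follows that $A_k\Lambda_\epsilon u$ is bounded in $L^2$. It converges to $A_k\Lambda_0u$ as a distribution, so $A_k\Lambda_0u\in L^2$ for every $k$. Since $A_k$ agrees with $A_k\Lambda_0^-A_{k+1}\Lambda_0$ modulo $\Psi^{-\infty}$, we get $A_ku\in H^r$. This proves the claim.

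In particular $A_0u\in H^s$. As $\chi_0=1$ on a conic neighborhood of $x$ for large $\zeta$, we conclude that $x\notin\WF^s(u)$. \qed

\section{Construction of Symbols}\label{sect:construction}

This section proves Lemma~\ref{lem:symbols}. We keep the notation of Section~\ref{sect:geometric}.

\subsection{Smoothing the weight}

The set
\[
\Omega_1=\{y\in\Omega:\ \dist(y,K)<2\delta,\ \rho(y)>3\delta\}
\]
is relatively compact in $\Omega$. Cover its closure by finitely many charts in $\Omega$, with a subordinate partition of unity $\phi_i(y)$. In the $i$th chart write $z=(\ell,y)$, and for large $\ell$ set
\[
F_i(z)=\int F_0(z+e^{-\ell/4}w)\,\kappa(w)\,dw,\qquad F=\sum_i\phi_iF_i .
\]
Here $0\le\kappa\in C_c^\infty(\RR^{2n-1})$ has integral $1$.

Taking $z'=z+e^{-\ell/4}w$ as the variable of integration shows that $F$ is smooth, with
\begin{equation}\label{eq:Fsymbol}
|\partial_{\ell,y}^\alpha F|\le C_\alpha e^{|\alpha|\ell/4}.
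\end{equation}
The Lipschitz bound in Lemma~\ref{lem:geometric} gives $F_i-F_0=O(e^{(\gamma-1/4)\ell})$. For fixed $w$, the derivative of $z'$ along $Y$ is $Y(z')+O(e^{-\ell/4})$. Differentiating under the integral, we therefore find
\[
YF_i(z)=\int(YF_0)(z')\,\kappa(w)\,dw+O(e^{(\gamma-1/4)\ell})\le Ce^{(\gamma-1/4)\ell}.
\]
Since $YF=\sum\phi_iYF_i+\sum(Y\phi_i)(F_i-F_0)$ over $\Omega_1$, there are $C_0$ and $\ell_1$ such that, on $[\ell_1,\infty)\times\Omega_1$,
\begin{equation}\label{eq:F}
YF\le C_0\zeta^{-2\nu},\qquad F=0\ \text{over }B(x,\tfrac\delta2),\qquad F=1\ \text{over }\{\rho\le\tfrac72\delta\}.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:symbols}}

Choose tubular coordinates $(y,\hat p)$ on $S^*X$ near $\overline{\Omega_1}$, with $y\in\hS$ and $\hat p=p/\zeta$. Let $O=\{y\in\Omega_1,\ |\hat p|<\delta'\}$, with $\delta'$ so small that $O\Subset U$. Extend $F$ and $Y$ to be independent of $\hat p$. The estimates \eqref{eq:Fsymbol} say that $F$ is a symbol of class $S^0_*$ over $O$. The vector field $\pm H_p-Y$ is smooth, invariant under translation in $\ell$, and zero at $\hat p=0$. Consequently
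\[
\pm H_pF=YF+p\,h,\qquad h\in S_*^{-3/4}.
\]

The set $K_0=K\cap\{\rho\geq\frac72\delta\}$ is a compact subset of $\Omega_1$ containing $x$. Choose the following cutoffs:
\begin{itemize}
\item real $\psi_k\in C_c^\infty(O)$, equal to $1$ near $K_0$, with $\psi_{k+1}=1$ near $\supp\psi_k$;
\item nonincreasing $\omega_k\in C^\infty(\RR)$, equal to $1$ near $(-\infty,0]$ and supported in $(-\infty,1)$, with $\omega_{k+1}=1$ near $\supp\omega_k$;
\item a real function $\theta(\ell)$, supported in $\ell>\ell_1$ and equal to $1$ for large $\ell$.
\end{itemize}
Define $\chi_k=\theta\,\psi_k\,\omega_k(F)$, which has property (1). Put
\[
m_k=2\theta^2\psi_k^2\,\omega_k(F)\,\omega_k'(F)\le0,
\]
and
\begin{align*}
b_k&=m_k\,(YF-C_0\zeta^{-2\nu}), & e_k&=\pm\theta^2\omega_k(F)^2H_p(\psi_k^2),\\
h_k&=m_kh, & j_k&=C_0m_k\zeta^{-2\nu}\pm\psi_k^2\omega_k(F)^2H_p(\theta^2).
\end{align*}
The required identity is the product rule. Property (2) is clear, and (3) follows from \eqref{eq:F}. By the last part of \eqref{eq:F}, $e_k$ is supported over the compact set
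\[
Z_k=\supp d\psi_k\cap\{(y,\hat p):\ \rho(y)\geq\tfrac72\delta\}.
\]
A point of $Z_k\cap K$ would have $\hat p=0$, and so would belong to $K_0$, near which $d\psi_k=0$. This proves (4). \qed

\section{Proof of Theorem~\ref{thm:converse}}\label{sect:converse}

The gap plays no role in this section. We start from the normalization of Section~\ref{sect:normalization}. Conjugating $P$ by an invertible operator with principal symbol $\zeta^s$, we reduce to $s=0$. In case $(-)$ we also replace $P$ by $-P$. By \eqref{eq:sign}, in both cases
\begin{equation}\label{eq:betapos}
\beta\geq c>0\quad\text{over a neighborhood of $\overline U$, for large $\zeta$.}
\end{equation}
The arcs used in the definition of $\KK_\pm(U)$ are now forward integral curves of $H_p$. The auxiliary operators $A$, $B$, $G$, $G'$ below are classical of order $0$.

\subsection{Solvability and quasimodes}

\begin{lem}\label{lem:solve}
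There is $S\in\Psi^0$, with $\WF'(S)\cap\overline U=\emptyset$, such that for every $g\in L^2$ the equation $(P+iS)v=g$ has a solution with $\|v\|\le C\|g\|$.
\end{lem}

\begin{proof}
By \eqref{eq:betapos}, we can choose a symmetric $S_0\in\Psi^0$, microsupported away from $\overline U$, so that $\frac{P-P^*}{2i}+S_0$ has principal symbol at least $c$ everywhere, for large $\zeta$. By G\r{a}rding's inequality, we can add a smoothing operator to $S_0$ to obtain $S$ with
\[
\im\lrangle{(P+iS)w,w}\geq\tfrac c2\|w\|^2,\qquad w\in C^\infty(X).
\]
Hence $\|(P+iS)^*w\|\geq\frac c2\|w\|$, and the Hahn--Banach theorem gives $v$.
\end{proof}

\begin{lem}\label{lem:quasimode}
Let $x(t)$, $t\in I$, be the projection to $S^*X$ of an integral curve of $H_p$ in $\Sigma$. Suppose that $I$ is a compact interval and that $x:I\to U$ is injective. There is a smooth function $\Theta>0$ on $I$, with $\Theta'\geq2c\,\Theta$, having the following property. For every real $a\in C_c^\infty(I^\circ)$ there are $w_j\in C^\infty(X)$, tending to $0$ in $H^r$ for all $r<0$, such that for every classical $A\in\Psi^0$,
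\[
\|Aw_j\|^2\to\int_I|\sigma(A)(x(t))|^2a^2\,\Theta\,dt,\qquad
\|APw_j\|^2\to\int_I|\sigma(A)(x(t))|^2(a')^2\,\Theta\,dt .
\]
\end{lem}

\begin{proof}
We use the normal form along a compact bicharacteristic arc with injective projection to $S^*X$ \cite[Propositions 26.1.6 and 26.1.3$'$]{H4}. Let $J=\{(t,0;\varepsilon_n):t\in I\}\subset T^*\RR^n$, where $\varepsilon_n=(0,\ldots,0,1)$. The normal form provides a homogeneous canonical transformation, defined near $J$, which takes $(t,0;\varepsilon_n)$ to the point at time $t$ of the given curve. It also provides an associated Fourier integral operator $\Phi$ of order $0$, elliptic along $J$, such that $P\Phi-\Phi D_1$ is microlocally smoothing near $J$.

Write $y=(y_1,y')\in\RR^n$, take $g\in C_c^\infty(\RR^{n-1})$ with $\|g\|=1$, and set
\[
g_\lambda(y')=\lambda^{(n-1)/4}g(\lambda^{1/2}y')\,e^{i\lambda y_n}.
\]
As $\lambda\to\infty$, the functions $a(y_1)g_\lambda(y')$ tend to $0$ in $H^r$ for $r<0$. They are $O(\lambda^{-\infty})$ microlocally outside the cone generated by $J$. For $D\in\Psi^0(\RR^n)$ and real $a,\tilde a\in C_c^\infty(I^\circ)$ we have
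\begin{equation}\label{eq:packet}
\lrangle{D(ag_\lambda),\tilde ag_\lambda}=\int\sigma(D)(t,0;\lambda\varepsilon_n)\,a\tilde a\,dt+o(1).
\end{equation}
Choose $\lambda_j\to\infty$ so that $\sigma(\Phi^*\Phi)(t,0;\lambda_j\varepsilon_n)$ converges in $C^\infty(I)$. Its limit $\Theta$ is positive by ellipticity. Let $w_j=\Phi(ag_{\lambda_j})$. Then $Pw_j=-i\Phi(a'g_{\lambda_j})+o(1)$ in $L^2$, and the two limits follow from \eqref{eq:packet} and Egorov's theorem.

It remains to prove the differential inequality. By \eqref{eq:packet},
\[
\im\lrangle{Pw_j,w_j}\to-\int aa'\Theta\,dt=\frac12\int a^2\Theta'\,dt .
\]
The left side equals $\lrangle{\frac{P-P^*}{2i}w_j,w_j}$. By \eqref{eq:betapos} and \eqref{eq:packet}, its limit is at least $c\int a^2\Theta\,dt$. Since $a$ is arbitrary, $\Theta'\geq2c\,\Theta$.
\end{proof}

\subsection{The category argument}

Let $\mathcal E$ be the space of $u\in\bigcap_{r<0}H^r(X)$ such that $\WF(Pu)\cap U=\emptyset$ and $\WF^0(u)\cap U\subset K$. It is a Fr\'echet space with the seminorms
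\[
\|u\|_r\ \ (r<0),\qquad\|GPu\|_M\ \ (\WF'(G)\subset U),\qquad\|Bu\|\ \ (\WF'(B)\subset U\setminus K),
\]
of which countably many suffice. We shall prove the following.

\begin{lem}\label{lem:meagre}
If $A$ is elliptic at some $x\in K$, then $\{u\in\mathcal E:Au\in L^2\}$ is meagre in $\mathcal E$.
\end{lem}

This implies the theorem. Indeed, take a countable base for the topology of $U$. For each member $V$ which meets $K$, choose $A_V$ microsupported in $V$ and elliptic at a point of $K$. By Baire's theorem there is $u\in\mathcal E$ with $A_Vu\notin L^2$ for all such $V$. Then $\WF^0(u)\cap U$ is a closed dense subset of $K$, so it equals $K$.

\begin{proof}[Proof of Lemma~\ref{lem:meagre}]
Suppose not. Then one of the closed, convex, symmetric sets $\{u\in\mathcal E:\|Au\|\le j\}$ has an interior point. Hence there are $r<0$, $M$, $G$ and $B$ as above with
\begin{equation}\label{eq:closedgraph}
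\|Au\|\le C\bigl(\|u\|_r+\|GPu\|_M+\|Bu\|\bigr),\qquad u\in\mathcal E .
\end{equation}
Let $G'$ be the identity near $\WF'(G)$, with $\WF'(G')\subset U$. Given $w\in C^\infty(X)$, solve $(P+iS)v=G'Pw$ by Lemma~\ref{lem:solve}. Then $w-v\in\mathcal E$, and
\[
GP(w-v)=G(\Id-G')Pw+iGSv .
\]
The operators $G(\Id-G')P$ and $GS$ are smoothing. Applying \eqref{eq:closedgraph} to $w-v$ and using $\|v\|\le C\|G'Pw\|$, we obtain
\begin{equation}\label{eq:false}
\|Aw\|\le C\bigl(\|w\|_r+\|G'Pw\|+\|Bw\|\bigr),\qquad w\in C^\infty(X).
\end{equation}

We show that \eqref{eq:false} is false. Choose an open set $U'\Subset U$ containing $x$ and $\WF'(G')$, and fix $T_0>0$. Let $x(t)$ be the bicharacteristic with $x(0)=x$. We define a compact interval $I_-\subset(-\infty,0)$ as follows.
\begin{enumerate}
\item[(i)] If $x(t)\in U'$ for $-T_0-1\le t\le0$, let $I_-=[-T_0-1,-T_0]$.
\item[(ii)] Otherwise, let $I_-$ be a short interval which $x(t)$, followed backward, traverses just before it first meets $\partial U'$. We choose it so that $x(I_-)\cap\WF'(G')=\emptyset$.
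\end{enumerate}
In both cases, property (a) shows that $x(t)\in K\cap U'$ for $\min I_-\le t\le0$.

By property (b), there are arcs $x_k(t)$, with $x_k(0)\to x$, converging to a limit bicharacteristic which lies in $K$. For large $k$, the arc $x_k$ meets $\partial U'$ at a first time $T_k>0$. Extend it backward to $I=[\min I_-,T_k]$. Fix $k$ so large that $x_k(I)$ avoids $\WF'(B)$, that $x_k(t)\in U'$ for all $t\in I$ other than $T_k$, and that in case (ii) $x_k(I_-)$ avoids $\WF'(G')$. The map $x_k$ is injective on $I$, since otherwise its whole orbit would be periodic or stationary and contained in $U'$. There are also $t_1,c_1>0$, independent of $T_0$ and of large $k$, such that $T_k>2t_1$ and $|\sigma(A)|\geq c_1$ on $x_k([0,t_1])$.

Apply Lemma~\ref{lem:quasimode} to $x_k$. Let $a$ rise from $0$ to $1$ within $I_-$, with $|a'|\le2$ there in case (i). Let it stay equal to $1$ until it returns to $0$, after time $t_1$ and so close to $T_k$ that $x_k(t)\notin\WF'(G')$ while it does so. Since $\Theta'\geq2c\,\Theta$,
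\[
\lim_j\|Aw_j\|^2\geq c_1^2t_1\Theta(0),\qquad
\lim_j\|G'Pw_j\|^2\le Ce^{-2cT_0}\Theta(0),
\]
with $C$ independent of $T_0$; in case (ii) the second limit is $0$. Also $\|Bw_j\|\to0$ and $\|w_j\|_r\to0$. For large $T_0$ this contradicts \eqref{eq:false}.
\end{proof}

\section{Special Cases and Examples}\label{sect:examples}

\subsection{Normally hyperbolic manifolds of radial points}

Under a nondegeneracy assumption, limit bicharacteristics can be replaced by actual ones.

\begin{cor}\label{cor:NH}
Suppose that the radial points near $q$ form a submanifold $L\subset\hS$, of any dimension, and that the linearization of $W$ on $T_q\hS/T_qL$ has no eigenvalue with real part $0$. Let $q\in\WF^s(u)\setminus\WF^{s-m+1}(Pu)$, and let $s_\pm$ be the thresholds of $\{q\}$.
\begin{itemize}
\item If $s<s_-$, there is $y\neq q$ such that $\varphi_t(y)\in\WF^s(u)$ for $t\geq0$ and $\varphi_t(y)\to q$ as $t\to\infty$.
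\item If $s>s_1>s_+$ and $q\notin\WF^{s_1}(u)$, the same holds with $\varphi_{-t}$ in place of $\varphi_t$.
\end{itemize}
\end{cor}

\begin{proof}
Take coordinates $(y',y'')$ on $\hS$, centered at $q$, with $L=\{y'=0\}$. Along an ascending or descending arc we have $\dot y'=\mathcal A(y)y'$ and $|\dot y''|\le C|y'|$, where $\mathcal A(0)$ is a hyperbolic matrix. Solve forward for the stable part of $y'$ and backward for the unstable part, treating $\mathcal A(y)-\mathcal A(0)$ as a small perturbation. For an arc of duration $T$ in a small neighborhood $U$ of $q$, this gives
\[
|y'(t)|\le C\bigl(e^{-ct}|y'(0)|+e^{-c(T-t)}|y'(T)|\bigr).
\]
Integrating the equations, we get $|y(t)|\le C(|y(0)|+e^{-c(T-t)})$.

By Theorem~\ref{thm:general}, some limit bicharacteristic $\Gamma$ from $q$ lies in $\WF^s(u)\cap U$. Truncate the approximating arcs $y_j$ at times $T_j$ so that $y_j(T_j)\to y\in\partial U$. Since $q$ is fixed by the flow, $T_j\to\infty$. The points $\lim_jy_j(T_j-t)$, $t\geq0$, form the required half of the orbit of $y$. They belong to $\Gamma$ and are within $Ce^{-ct}$ of $q$. Finally, replace $y$ by a point far enough along this curve.
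\end{proof}

If $L$ is the image of a conic Lagrangian submanifold, the linearization on $T_q\hS/T_qL$ is $-\Id$ by \cite[Lemma 2.1]{HV}. No point $y\neq q$ then has $\varphi_{-t}(y)\to q$. The two parts of Corollary~\ref{cor:NH} thus give the two parts of \cite[Theorems 1.4 and 1.5]{HV}.

\subsection{Propagation inside the radial set}

Given a real vector field $V$ on $\RR^{n-1}_y$, consider the operator
\begin{equation}\label{eq:model}
P=-zD_z+V(y)\cdot D_y\qquad\text{on }\RR_y^{n-1}\times\RR_z .
\end{equation}
Let $(\xi,\zeta)$ be dual to $(y,z)$. We work where $\zeta>0$ and put $\eta=\xi/\zeta$. Then $(y,\eta)$ are coordinates on $\hS=\{z=V\cdot\eta\}$, and
\[
W:\quad\dot y=V(y),\quad\dot\eta=-(\Id+dV(y)^{T})\eta;\qquad f=\tfrac12(1-\operatorname{div}V).
\]
In particular, the flow on $\{\eta=0\}$ is that of the arbitrary vector field $V$.

Take $n=3$ and $V=(y_2^2,0)$, and let $U$ be a small coordinate box around $y=\eta=0$. The radial points form the line $\{y_2=0,\ \eta=0\}$, and $s_0=\frac12$. The flow contracts $\eta$, preserves $y_2$, and increases $y_1$ when $y_2\neq0$. So the only ascending limit bicharacteristic from a radial point is the part of the line to its right. For solutions above the threshold, a singularity at one radial point therefore forces singularities at all the radial points of $U$ to its right. By Theorem~\ref{thm:converse} it forces none to its left. Below the threshold, the half-lines extending to the left occur as wavefront sets instead.

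\subsection{Homogeneous commutants do not suffice}\label{sect:memory}

In \eqref{eq:model} take $n=3$ and $V=\epsilon\,(y_1(1-y_1),\,(2y_1-1)y_2)$. This field has saddles at $(0,0)$ and $(1,0)$, connected by the segment
\[
R=\{0\le y_1\le1,\ y_2=0,\ \eta=0\}.
\]
Over $R$, the linearized flow preserves the $y$ and $\eta$ directions, and its rates of growth in them are $O(\epsilon)$ and $-1+O(\epsilon)$. So $R$ has a gap for small $\epsilon$.

Let $U$ be a small box around $R$. Let $K\subset U\cap\{\eta=0\}$ be the union of $R$, the incoming branch $\{y_1=0,\ y_2>0\}$ and the outgoing branch $\{y_1=1,\ y_2<0\}$. Near either saddle taken separately, $K$ satisfies the conditions defining $\KK_+$. However, arcs which start near a point $x$ of the incoming branch remain in $\{y_2>0\}$. They cannot follow $K$ to $\partial U$, so $K\notin\KK_+(U)$. By Theorem~\ref{thm:general}, $K$ is not the wavefront set of a solution above the threshold.

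A homogeneous commutant proving this would require $\chi\in C_c(U)$, positive at $x$ and nondecreasing along the flow on $K$. Such a function would be positive at both saddles, and then bounded below by a positive constant on the outgoing branch. This is incompatible with compact support in $U$.

\subsection{The gap cannot be omitted}

For larger dilating sets, a singularity can diffract across a saddle connection. In \eqref{eq:model} take $n=2$ and $V=2y(1-y)$, so that $\dot\eta=-(3-4y)\eta$. The set $R=\{0\le y\le1,\ \eta=0\}$ is dilating, and $s_+\le\frac32$. Let $\theta$ be smooth, with $\theta=0$ for $\zeta\le1$ and $\theta=1$ for $\zeta\geq2$, and define
\[
u=\int e^{iz\zeta}\theta(\zeta)\,\hat u(y,\zeta)\,d\zeta,\qquad
\hat u=\frac{y_+^2}{\zeta\,((y-1)\zeta^2+iy)^2}.
\]
The function $\zeta^2(y-1)/y$ is constant along the flow, so $(\zeta\partial_\zeta+1+V\partial_y)\hat u=0$. Hence $Pu$ is microlocally smooth where $\zeta>0$.

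We locate the singularities of $u$ using the Fourier transform of $\chi(y)\hat u$ in $y$, for cutoffs $\chi$ and $|\xi|\le C\zeta$.
\begin{itemize}
\item Away from $y=1$, $\hat u$ is $\zeta^{-5}y_+^2$ times a symbol of order $0$ in $\zeta$ which is smooth in $y$ and equals $1$ at $y=0$. The transform is $O(\zeta^{-5})$. It decreases rapidly in $\xi$ if $0\notin\supp\chi$, and is asymptotic to $2\zeta^{-5}(i\xi)^{-3}$ if $\chi=1$ near $0$. Thus the points of $\hS$ with $y=0$ and $\eta\neq0$ belong to $\WF^7(u)$.
\item Near $y=1$, $\hat u$ is holomorphic for $\im y\geq0$, since its pole is at $y=\zeta^2/(\zeta^2+i)$. Deforming the contour to $\im y=1/\zeta$ where $\chi=1$ shows that the transform is $O(\zeta^{-3})$. Holomorphy also shows that it decreases rapidly in the directions with $\eta<0$.
\end{itemize}
It follows that $\WF^{7/4}(u)$ does not meet a neighborhood of $R$, and that $\WF(u)\cap\{\eta<0\}\subset\{y=0\}$. Also $u=0$ for $y<0$.

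Let $U$ be a tubular neighborhood of the rectangle $\{-a<y<1+a,\ |\eta|<a\}$ in $\hS$, with $a>0$ arbitrarily small. The point $x=(0,-a/2)$ belongs to $\WF^7(u)$. Ascending arcs starting near $x$ remain in $\{\eta<0,\ y<1\}$, and $|\eta|$ increases along them only where $y>\frac34$. To approach $\partial U$, such an arc must pass through $\{y=-a/2\}$ or through $\{\eta=-\frac34a,\ \frac34\le y\le1\}$. Both sets are disjoint from $\WF(u)$. So no ascending limit bicharacteristic from $x$ lies in $\WF^7(u)$, and the conclusion of Theorem~\ref{thm:general} fails for this $R$, with $s_1=\frac74$ and $s=7$.

\end{document}
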